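\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\GD}{\mathrm{GRTMD}}
\newcommand{\FOLD}{\mathrm{FOLD}}

\begin{document}
\title[Cyclotomic Grothendieck--Teichm\"uller groups of level $2^r$]{Cyclotomic Grothendieck--Teichm\"uller groups of level $2^r$ and the motivic Galois group}
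\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For $N=2^r\geq4$, we show that one explicit equation cuts the motivic Galois group of mixed Tate motives over $\Z[\mu_N,1/2]$ out of Enriquez's cyclotomic Grothendieck--Teichm\"uller group. We also show that Enriquez's group, with all distribution relations imposed, is strictly larger than the motivic image for every $N\geq4$ divisible by $2$ or $3$.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to describe, by equations of Grothendieck--Teichm\"uller type, the motivic Galois group of mixed Tate motives over $\Z[\mu_N,1/N]$ when $N$ is a power of two. We begin with the setting and the known cases.

Let $\mathbb{G}_m\ltimes\mathcal{U}_N$ be this Galois group for the canonical fiber functor, with $\mathcal U_N$ prounipotent. Let $\ff_N$ be the completed free Lie algebra on letters $e^a$, $a\in\{0\}\cup\mu_N$. The action on the canonical path from $0$ to $1$ in $\mathbb{G}_m\setminus\mu_N$ gives a morphism
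\[
\lambda_N:\mathcal{U}_N\to\exp\ff_N
\]
(see \cite[Section 5]{DG}). It is injective for $N=1$ by Brown \cite{Br}, for $N\in\{2,3,4,8\}$ by Deligne \cite{De}, and for all powers of $2$ and $3$ by Hirose \cite{H2}. Its image lies in Enriquez's cyclotomic analogue $\mathrm{GRTM}_{(\bar1,1)}(N)$ \cite{En} of Drinfeld's group $\mathrm{GRT}_1$ \cite{Dr}. More precisely, it lies in the subgroup $\GD(N)=\GD_{(\bar1,1)}(N)$ defined by the distribution relations. The following question is raised in \cite[Remark 2.12]{EF} and \cite{H1}.

\begin{problem}\label{prob}
Is $\im(\lambda_N)$ equal to $\GD(N)$? If not, is it a subgroup defined by similar equations?
\end{problem}

Equality for $N=2$ is the main theorem of \cite{H1}, which builds on work of Hirose and Sato \cite{HS}. Equality for $N=1$ is the Deligne--Drinfeld conjecture, recently proved in \cite{OA}; see also \cite{Wi,H3}. To our knowledge, no case with $N\geq3$ has been settled. Kupers, Rudenko and Sierra \cite{KRS} have presented the motivic Lie coalgebra of a number field by generators and relations, but their presentation uses polylogarithms at all elements of the field.

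In Section \ref{sec:fold} we introduce a five-term equation, which we call the \emph{folded pentagon equation}. Our main results are the following.

\begin{thm}\label{thm:main}
Let $N=2^r\geq4$. Then $\im(\lambda_N)$ is the closed subscheme of $\GD(N)$ defined by the folded pentagon equation \eqref{eq:fold}.
\end{thm}

\begin{thm}\label{thm:neg}
If $N\geq4$ is divisible by $2$ or $3$, then $\im(\lambda_N)\subsetneq\GD(N)$.
\end{thm}

\begin{rem}
Together with the cases $N=1,2$, these theorems answer Problem \ref{prob} for every power of two. They also show that $N=2$ is the only even level with $\im(\lambda_N)=\GD(N)$. Theorem \ref{thm:neg} agrees with the computations of Zhao \cite{Zh}, who found in low levels and weights that the double shuffle and distribution relations are insufficient. We do not obtain equations for $\im(\lambda_N)$ when $N$ is not a power of two. We also leave the first question of Problem \ref{prob} open for $N=3$ and for $N\geq5$ prime to $6$.
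\end{rem}

We deduce Theorem \ref{thm:main} from a stronger statement, in which the mixed pentagon equation is not assumed. Fix a generator $\zeta$ of $\mu_N$ and put $\nu=\{\zeta^j\mid j\equiv1\bmod 4\}$. Let $Z_N$ be the scheme of group-like series in $e^0$ and the $e^a$, $a\in\nu$, whose coefficient of $e^0$ is zero. Let $\FOLD(N)\subset\exp\ff_N$ be defined by the special action condition, one distribution relation and the folded pentagon equation (Definition \ref{def:fold}).

\begin{thm}\label{thm:strong}
Let $N=2^r\geq4$. Then $\lambda_N$ is an isomorphism from $\mathcal U_N$ onto $\FOLD(N)$. Setting $e^a=0$ for $a\in\mu_N\setminus\nu$ gives an isomorphism $\FOLD(N)\simeq Z_N$.
\end{thm}

Thus the equations of $\FOLD(N)$ generate all relations among motivic cyclotomic multiple zeta values of level $2^r$, modulo the motivic $2\pi i$.

Let us outline the proof. We move the points of $\nu$ by $z^{-1}$ and those of $\nu^{-1}$ by $z$, and compare $z=1$ with $z=0$. This family is modelled on the family $\{0,-1,z,-z^2\}$ of \cite{HS}, and the resulting equation is a confluence relation in the sense of that paper. Its linearization is a fixed point equation. We reduce it modulo $2$ and take the part of lowest depth, as in \cite{De,HS}. We then show that a fixed point is determined by its coefficients in the letters $e^0$ and $e^a$, $a\in\nu$. This gives an upper bound, and the matching lower bound is the basis theorem of \cite{H2}. Theorem \ref{thm:neg} comes from explicit solutions of weights two and three. In weight two these use the dihedral functions studied by Goncharov \cite{Go}.

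Section \ref{sec:GT} recalls Enriquez's group and the motivic results that we use. Section \ref{sec:fold} defines the folded pentagon equation and proves that it holds on $\im(\lambda_N)$. Section \ref{sec:mod2} contains the argument modulo $2$, and Section \ref{sec:low} constructs the solutions of low weight. The three theorems are proved in Section \ref{sec:proof}.

\section{The cyclotomic Grothendieck--Teichm\"uller group}\label{sec:GT}

Our conventions are those of \cite{H1}; in particular, paths are composed from right to left. The \emph{weight} of a word is its length, and its \emph{depth} is the number of its letters other than $e^0$.

For $T\subset\mu_N$, put $E_T=\sum_{a\in T}e^a$, and let $h|_T$ be obtained from $h$ by setting $e^a=0$ for $a\in\mu_N\setminus T$. Put $e^\infty=-e^0-E_{\mu_N}$. For $b\in\mu_N$ and $d\mid N$, define Lie algebra homomorphisms by
\begin{align*}
\tau_b&:e^0\mapsto e^0,\ e^a\mapsto e^{ab}, & \sigma&:e^0\mapsto e^\infty,\ e^a\mapsto e^{1/a},\\
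\pi_d&:e^0\mapsto d\,e^0,\ e^a\mapsto e^{a^d}, & \delta_d&:h\mapsto h|_{\mu_{N/d}}.
\end{align*}
For $h\in\exp\ff_N$, put $h_\infty=\sigma(h)^{-1}h$.

\begin{defn}[\cite{En,EF}]
The scheme $\GD(N)$ consists of the $h\in\exp\ff_N$ whose coefficients of $e^0$ and $e^1$ vanish, for which $g=\delta_N(h)$ lies in $\mathrm{GRT}_1$, and which satisfy
\begin{gather}
h^{1,2,34}h^{12,3,4}=g^{2,3,4}h^{1,23,4}h^{1,2,3},\qquad \tau_\zeta(h_\infty)=h_\infty,\label{eq:PO}\\
e^0+\sum_{a\in\mu_N}\tau_a(h)^{-1}e^a\,\tau_a(h)+h_\infty^{-1}e^\infty h_\infty=0,\label{eq:S}\\
\pi_d(h)=\exp(\kappa_de^1)\,\delta_d(h)\qquad(d\mid N),\label{eq:D}
\end{gather}
where $\kappa_d$ is the coefficient of $e^1$ in $\pi_d(h)$. These are the mixed pentagon and octagon equations, the special action condition, and the distribution relations. Omitting \eqref{eq:D} gives $\mathrm{GRTM}_{(\bar1,1)}(N)$.
\end{defn}

Both schemes are groups. We write $\mathfrak{grtmd}(N)\subset\mathfrak{grtm}(N)$ for their graded Lie algebras, which are defined by the linearized equations. Write $\psi(u;v_a)$ for the substitution $e^0\mapsto u$, $e^a\mapsto v_a$. If $\delta_N\psi=0$, the linearized mixed pentagon equation reads
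\begin{multline}\label{eq:linP}
\psi(t^{12};t^{23}_a+t^{24}_a)+\psi(t^{13}+T^{23};t^{34}_a)\\
=\psi(t^{12}+t^{13}+T^{23};t^{24}_a+t^{34}_a)+\psi(t^{12};t^{23}_a),
\end{multline}
where $T^{23}=\sum_at_a^{23}$. It takes place in Enriquez's Lie algebra $\mathfrak t_{4,N}$. We only need to know that there $[t^{12},t^{34}_a]=[t^{13},t^{24}_a]=0$, and that $t^{23}_a+t^{24}_{ab}+t^{34}_b$ commutes with each of its three summands. With $\psi_\infty=\psi-\sigma\psi$, the remaining equations become $\tau_\zeta\psi_\infty=\psi_\infty$ and
\begin{gather}
\sum_{a\in\mu_N}[e^a,\tau_a\psi]+[e^\infty,\psi_\infty]=0,\label{eq:linS}\\
\pi_d\psi-\delta_d\psi\in\Q e^1.\label{eq:linD}
\end{gather}

Up to a global sign, the bracket of $\mathfrak{grtm}(N)$ is the Ihara bracket
\[
\{\psi,\psi'\}=[\psi,\psi']+D_\psi\psi'-D_{\psi'}\psi,
\]
where $D_\psi$ is the derivation with $D_\psi e^0=0$ and $D_\psi e^a=[e^a,\tau_a\psi]$. The maps $\pi_d$ and $\delta_d$ respect this bracket, because $\pi_dD_\psi=D_{\pi_d\psi}\pi_d$ and $\delta_dD_\psi=D_{\delta_d\psi}\delta_d$.

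The image $\im(\lambda_N)$ is a closed subgroup of $\GD(N)$ (see \cite[Remark 2.12]{EF}). Let $\mm=\bigoplus_n\mm_n$ be its graded Lie algebra. We use two results about it.

\begin{thm}[{Deligne--Goncharov \cite[Th\'eor\`eme 6.8]{DG}}]\label{thm:DG}
Let $N\geq3$ and $\psi\in\mm_n$, and let $\sum_{a\in\mu_N}\alpha(a)\operatorname{ad}(e^0)^{n-1}e^a$ be the part of $\psi$ of depth one. Then $\alpha(1/a)=(-1)^{n-1}\alpha(a)$, and
\[
\alpha(a^d)=d^{n-1}\sum_{b\in\mu_d}\alpha(ab)\qquad(d\mid N,\ (n,a^d)\neq(1,1)).
\]
If $\alpha=0$, then $\psi\in[\mm,\mm]$. Moreover $\dim\mm_1=\varphi(N)/2+\omega(N)-1$, where $\omega(N)$ is the number of primes dividing $N$.
\end{thm}

\begin{thm}[{Hirose \cite[Theorem 11]{H2}; cf.\ \cite{De} for $N=4,8$}]\label{thm:basis}
Let $N=2^r\geq4$. The motivic iterated integrals
\[
I^{\mathfrak a}(0;a_1,\{0\}^{l_1},\dots,a_m,\{0\}^{l_m};1)\qquad(m\geq0,\ a_i\in\nu,\ l_i\geq0)
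\]
form a basis of $\mathcal O(\mathcal U_N)$. Equivalently, $\gamma\mapsto\lambda_N(\gamma)|_\nu$ is an isomorphism of schemes $\mathcal U_N\simeq Z_N$.
\end{thm}

\section{The folded pentagon equation}\label{sec:fold}

In this section and the next, $N=2^r\geq4$. Put $\bar\nu=\nu^{-1}$, $\mu_N^*=\nu\sqcup\bar\nu$ and $S=\{0\}\cup\mu_N$, so that $\mu_N=\mu_{N/2}\sqcup\mu_N^*$. For $a\in S$, define
\[
x_a(z)=az^{k(a)},\qquad k(a)=\begin{cases}-1&a\in\nu,\\ 1&a\in\bar\nu,\\ 0&\text{otherwise.}\end{cases}
\]
For $a\neq b$, all zeros and poles of $x_a-x_b$ on the affine line lie in $\{0\}\cup\mu_N^*$. Indeed, if $a\in\nu$ and $b\in\bar\nu$, the zeros are the square roots of $a/b\in\zeta^2\mu_{N/4}$, and these are odd powers of $\zeta$. The other cases are clear.

For distinct $a,b\in S$, let $\partial_{ab}=\partial_{ba}$ be the derivation of $\ff_N$ with
\[
\partial_{ab}e^a=[e^a,e^b],\qquad\partial_{ab}e^b=[e^b,e^a],\qquad\partial_{ab}e^c=0\quad(c\neq a,b).
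\]
We work in $\ff_N\rtimes\Der^+\ff_N$, where $\Der^+$ denotes the derivations that raise the weight. For $c\in\{0\}\cup\mu_N^*$ and $j\in\{0,1\}$, put
\[
R_c=\sum_{\{a,b\}\subset S}\ord_{z=c}(x_a-x_b)\,\partial_{ab},\qquad
y^j_c=\sum_{a\in S\setminus\{j\}}\ord_{z=c}(j-x_a)\,e^a,
\]
where the first sum runs over two-element subsets. The nonzero $y^j_c$ are
\begin{equation}\label{eq:y}
y^0_0=E_{\bar\nu}-E_\nu,\qquad y^1_0=-E_\nu,\qquad y^1_c=e^c+e^{1/c}\quad(c\in\nu).
\end{equation}
Let $h^{[j]}$ be obtained from $h|_{\mu_N^*}$ by substituting $y^j_c+R_c$ for $e^c$, for all $c\in\{0\}\cup\mu_N^*$. Let $h'$ be obtained from $h|_{\mu_{N/2}}$ by substituting $e^0+E_{\bar\nu}$ for $e^0$.

\begin{defn}\label{def:fold}
The \emph{folded pentagon equation} for $h\in\exp\ff_N$ is
\begin{equation}\label{eq:fold}
h\cdot h^{[0]}=h^{[1]}\cdot h'\cdot(h_\infty|_{\bar\nu}).
\end{equation}
We let $\FOLD(N)$ be the closed subscheme of those $h\in\exp\ff_N$ whose coefficients of $e^0$ and $e^1$ vanish and which satisfy \eqref{eq:S}, \eqref{eq:D} for $d=2$, and \eqref{eq:fold}.
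\end{defn}

\begin{prop}\label{prop:motivic}
We have $\im(\lambda_N)\subset\FOLD(N)$.
\end{prop}

\begin{proof}
Only \eqref{eq:fold} needs proof. Let $M$ be the space of configurations $(t,(x_a)_{a\in S})$ of $N+2$ distinct points on the affine line. Its holonomy Lie algebra $\mathfrak p$ is the infinitesimal pure braid Lie algebra. The action of $\mathfrak p$ on its free ideal $\ff_N$ gives a homomorphism $\mathfrak p\to\ff_N\rtimes\Der^+\ff_N$, which sends the Knizhnik--Zamolodchikov form to
\[
\Omega=\sum_{a\in S}e^a\,d\log(t-x_a)+\sum_{\{a,b\}\subset S}\partial_{ab}\,d\log(x_a-x_b).
\]
We prove \eqref{eq:fold} in $\exp\mathfrak p$, keeping the same symbols for the generators.

Pull $\Omega$ back to the $(z,t)$-plane by $x_a=x_a(z)$, and blow up the origin. The square $0<z,t<1$ becomes a pentagon. At its corners, take the tangential base points \cite[\S15]{De89} that set $\log z$, $\log t$ and $\log(1-t)$ to zero whenever these diverge. The corners on the exceptional curve have local coordinates $(z,t/z)$ and $(z/t,t)$. These are monomials in $z$ and $t$, so the two sides meeting at each corner use the same base point. Restrict $\Omega$ to each side, discarding $d\log$ of the normal coordinate $t$, $1-t$ or $z$ when the side lies in the boundary. With $s=t/z$, we obtain the following forms.
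\[
\begin{array}{lll}
\text{side}&\text{path}&\text{form}\\ \hline
z=1&t:0\to1&\sum_{a\in S}e^a\,d\log(t-a)\\[2pt]
t=j\in\{0,1\}&z:0\to1&\sum_{c\in\{0\}\cup\mu_N^*}(y^j_c+R_c)\,d\log(z-c)\\[2pt]
\text{exceptional}&s:0\to\infty&e^0\,d\log s+\sum_{a\in\bar\nu}e^a\,d\log(s-a)\\[2pt]
z=0&t:0\to1&(e^0+E_{\bar\nu})\,d\log t+\sum_{a\in\mu_{N/2}}e^a\,d\log(t-a)
\end{array}
\]
Thus each side lies on a curve $\mathbb G_m\setminus T$ with $T\subset\mu_N$.

Let $\mathcal H$ be the Tannakian category of graded $\Q$-vector spaces $V$ equipped, for every embedding $\Q(\mu_N)\to\mathbb C$, with a mixed Hodge--Tate structure on $V\otimes\mathbb C$ whose associated graded is $V$. Let $\mathcal U_{\mathcal H}$ be the prounipotent part of its Tannakian group. Hodge realization is injective on the groups $\operatorname{Ext}^1(\Q(0),\Q(n))$, so it induces a surjection $\mathcal U_{\mathcal H}\to\mathcal U_N$ (see \cite[2.14]{DG}). Take a point $\gamma$ of $\mathcal U_{\mathcal H}$, and let $h$ be its image under $\lambda_N$. By functoriality for open immersions and for inversion, $\gamma$ sends the canonical path from $0$ to $1$ on $\mathbb G_m\setminus T$ to $h|_T$. It sends the canonical path from $0$ to $\infty$ to $h_\infty|_T$.

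The completed path spaces of $M$ between the five base points are pro-objects of $\mathcal H$. Their underlying graded space is the enveloping algebra of $\mathfrak p$, their Betti structures are spanned by the regularized holonomies of $\Omega$, and composition is a morphism in $\mathcal H$. The holonomy along any path in the curve carrying a side is obtained from the universal holonomy of that curve by substituting the residues in the table. This substitution is therefore a morphism in $\mathcal H$. Consequently $\gamma$ sends the canonical paths along the five sides to $h$, $h^{[0]}$, $h^{[1]}$, $h_\infty|_{\bar\nu}$ and $h'$.

There are two routes around the pentagon from the corner $z=s=0$ to the corner $z=t=1$. Along both, the canonical paths compose to the canonical path. Applying $\gamma$ gives \eqref{eq:fold}.
\end{proof}

\section{Reduction modulo two}\label{sec:mod2}

Let $\pr$ denote the projection of a semidirect product $\mathfrak g\rtimes\Der\mathfrak g$ onto $\mathfrak g$. The linearization of \eqref{eq:fold} gives
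\begin{equation}\label{eq:linF}
\psi=\pr\psi^{[1]}-\pr\psi^{[0]}+\psi'+\psi_\infty|_{\bar\nu}.
\end{equation}
The goal of this section is the following statement about the tangent space of $\FOLD(N)$ at $1$.

\begin{prop}\label{prop:inj}
Let $\psi\in\ff_N(\Q)$ be homogeneous in weight, with zero coefficients of $e^0$ and $e^1$. Suppose that $\psi$ satisfies \eqref{eq:linS}, \eqref{eq:linD} for $d=2$, and \eqref{eq:linF}. If $\psi|_\nu=0$, then $\psi=0$.
\end{prop}

\subsection{The part of lowest depth}
Suppose that $\psi\neq0$. Scale it so that it lies in the free Lie algebra over $\Z_{(2)}$ and has nonzero reduction modulo $2$. All our equations have integer coefficients, so they hold for the reduction. Let $f\neq0$ be the part of lowest depth of the reduction, and let $m$ be this depth. Then $m\geq1$ and $f|_\nu=0$. For the rest of the section we work over $\F_2$.

Let $\partial$ be the derivation with $\partial e^0=0$ and $\partial e^a=k(a)[e^a,e^0]$. Let $\Psi$ be the substitution
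\[
e^0\mapsto\partial,\qquad e^c\mapsto y^1_c+R_c\qquad(c\in\mu_N^*).
\]

\begin{lem}\label{lem:lead}
We have $f=\pr\Psi(f|_{\mu_N^*})+f|_{\mu_{N/2}}$.
\end{lem}

\begin{proof}
The reductions of $\psi$ and $\psi_\infty$ have no terms of depth less than $m$. The depth $m$ part of \eqref{eq:linS} says that the depth $m$ part of $\psi_\infty$ commutes with $e^0$. Since $m\geq1$, that part is zero.

Grade derivations by the amount by which they raise the depth. For $c\neq0$, the element $y^j_c+R_c$ is homogeneous of depth one. The element $y^j_0+R_0$ is the sum of $\partial$, which has depth zero, and terms of depth one. So the depth $m$ part of $\psi^{[j]}$ is obtained from $f|_{\mu_N^*}$ by $e^0\mapsto\partial$ and $e^c\mapsto y^j_c+R_c$. For $j=0$ this is a derivation by \eqref{eq:y}, and $\pr$ kills it. Finally, the depth $m$ part of $\psi'$ is $f|_{\mu_{N/2}}$. The lemma is now the depth $m$ part of \eqref{eq:linF}.
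\end{proof}

\subsection{Restriction to primitive roots}
Let $\fl$ be the free Lie algebra over $\F_2$ on $e^0$ and the $e^c$, $c\in\mu_N^*$. It is the quotient by the ideal generated by the $e^a$, $a\in\mu_{N/2}$. This ideal is stable under $\partial$ and under every $\partial_{ab}$, so $\Psi$ induces a homomorphism $\Phi:\fl\to\fl\rtimes\Der\fl$.

Put $H=\mu_{N/4}$ and $\Lambda=\F_2[H]$. Define linear maps $v,\bar v,w:\Lambda\to\fl$ by
\[
v(\eta)=e^{\zeta\eta},\qquad\bar v(\eta)=e^{1/(\zeta\eta)}\qquad(\eta\in H),\qquad w=v+\bar v.
\]
For $s\in H$, let $\theta(s)$ be the derivation of $\fl$ that kills $e^0$ and satisfies
\[
\theta(s)v(\eta)=[v(\eta),\bar v(s/\eta)],\qquad\theta(s)\bar v(\eta)=[\bar v(\eta),v(s/\eta)].
\]
Extend $\theta$ linearly to $\Lambda$.

If $a$ or $b$ lies in $\mu_{N/2}$, then $\partial_{ab}$ induces zero on $\fl$. For $a=\zeta\eta_1$ and $b=1/(\zeta\eta_2)$, the function $x_a-x_b$ vanishes at $c\in\mu_N^*$ exactly when $\eta_1\eta_2=(c/\zeta)^2$, and the zero is simple. Hence $R_c$ induces $\theta((c/\zeta)^2)$ on $\fl$, and
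\begin{equation}\label{eq:Phi}
\Phi(e^0)=\partial,\qquad\Phi(v(\eta))=w(\eta)+\theta(\eta^2),\qquad\Phi(\bar v(\eta))=\theta(\zeta^{-4}\eta^{-2}).
\end{equation}

Let $x=1+\zeta^4\in\Lambda$, where $\zeta^4$ is regarded as a generator of $H$. Since $H$ is a cyclic $2$-group, $\Lambda=\F_2[x]/(x^{N/4})$, and $(x)$ is the augmentation ideal. Put $v_j=v(x^j)$, $\bar v_j=\bar v(x^j)$ and $w_j=v_j+\bar v_j$ for $0\leq j<N/4$. Then $e^0$, the $v_j$ and the $\bar v_j$ freely generate $\fl$. Give $e^0$ \emph{degree} $0$, and give $v_j$ and $\bar v_j$ degree $j$. This grades $\fl$ and $\fl\rtimes\Der\fl$. On $\fl$ we have $\partial=\operatorname{ad}(e^0)$, which has degree $0$.

\begin{lem}\label{lem:theta}
\textup{(i)} All terms of $\theta(x^j)$ have degree at least $j$.

\textup{(ii)} The degree zero part $\theta_0$ of $\theta(1)$ kills $e^0$ and every $w_i$.
\end{lem}

\begin{proof}
Let $J$ be the augmentation ideal of $\Lambda\otimes\Lambda=\F_2[H\times H]$. Its power $J^n$ is spanned by the $x^i\otimes x^j$ with $i+j\geq n$. So the linear map $\Lambda\otimes\Lambda\to\fl$, $\lambda\otimes\lambda'\mapsto[v(\lambda),\bar v(\lambda')]$, sends $J^n$ into degrees at least $n$.

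(i) The element $\theta(x^j)v_i$ is the image of $x^i\otimes x^j$ under the automorphism $(\eta,s)\mapsto(\eta,s/\eta)$ followed by this linear map. The automorphism preserves $J^{i+j}$, so the result has degree at least $i+j$. The same argument applies to $\bar v_i$.

(ii) In characteristic two,
\[
\theta(1)w(\eta)=[v(\eta),\bar v(\eta^{-1})]+[v(\eta^{-1}),\bar v(\eta)].
\]
Thus $\theta(1)w_i$ is the image of $\phi_1(x^i)+\phi_2(x^i)$, where $\phi_1,\phi_2:\Lambda\to\Lambda\otimes\Lambda$ are the ring homomorphisms $\eta\mapsto\eta\otimes\eta^{-1}$ and $\eta\mapsto\eta^{-1}\otimes\eta$. Both send $x$ to $x\otimes1+1\otimes x$ modulo $J^2$. Hence $\phi_1(x^i)+\phi_2(x^i)\in J^{i+1}$, and $\theta(1)w_i$ has no term of degree $i$.
\end{proof}

\begin{lem}\label{lem:fixed}
If $q\in\fl$ satisfies $q=\pr\Phi(q)$ and $q|_\nu=0$, then $q=0$.
\end{lem}

\begin{proof}
The linear maps $\Lambda\to\Lambda$ given by $\eta\mapsto\eta^2$ and $\eta\mapsto\zeta^{-4}\eta^{-2}$ send $x^j$ into $(x^{2j})$, and they send $1$ into $1+(x)$. By \eqref{eq:Phi} and Lemma \ref{lem:theta}(i), $\Phi$ does not lower the degree. Its degree-preserving part $\Phi_0$ is the homomorphism given by
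\[
e^0\mapsto\partial,\qquad v_0\mapsto w_0+\theta_0,\qquad\bar v_0\mapsto\theta_0,\qquad v_j\mapsto w_j,\qquad\bar v_j\mapsto0\quad(j\geq1).
\]
Suppose that $q\neq0$, and let $q_0$ be its part of lowest degree. Then $q_0=\pr\Phi_0(q_0)$. The restriction $q\mapsto q|_\nu$ sets all $\bar v_j$ to zero and preserves the degree, so $q_0|_\nu=0$.

Let $\mathfrak w\subset\fl$ be the subalgebra generated by $e^0$ and the $w_j$. It is stable under $\partial$, and it is killed by $\theta_0$ by Lemma \ref{lem:theta}(ii). So $\Phi_0$ takes values in $\mathfrak w\rtimes\mathfrak d$, where $\mathfrak d$ is generated by $\partial$ and $\theta_0$. The natural homomorphism $\mathfrak w\rtimes\mathfrak d\to\mathfrak w\rtimes\Der\mathfrak w$ commutes with $\pr$ and kills $\theta_0$. Its composite with $\Phi_0$ kills every $\bar v_j$. Therefore $\pr\Phi_0(q_0)$ depends linearly on $q_0|_\nu$ alone, and so it is zero. This contradicts $q_0\neq0$.
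\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inj}]
Put $q=f|_{\mu_N^*}\in\fl$. The image of $f|_{\mu_{N/2}}$ in $\fl$ is zero because $m\geq1$, so Lemma \ref{lem:lead} gives $q=\pr\Phi(q)$. Also $q|_\nu=0$. Hence $q=0$ by Lemma \ref{lem:fixed}.

Lemma \ref{lem:lead} now says that $f=f|_{\mu_{N/2}}=\delta_2f$. By \eqref{eq:linD}, $f\equiv\pi_2f$ modulo $\F_2e^1$. Regard $\pi_2$ as the endomorphism $e^0\mapsto0$, $e^a\mapsto e^{a^2}$ of the free Lie algebra over $\F_2$. It fixes $e^1$, so $f\equiv\pi_2^rf$ modulo $\F_2e^1$. But $\pi_2^rf$ is a Lie polynomial in the single letter $e^1$, so $f\in\F_2e^1$. The coefficient of $e^1$ vanishes by assumption. Thus $f=0$, a contradiction.
\end{proof}

\section{Solutions of low weight}\label{sec:low}

In this section $N$ is arbitrary. We call a function on $\mu_N$ \emph{even} or \emph{odd} according to its behavior under $a\mapsto1/a$. Let $\xi$ be an even function with $\xi(1)=0$. We identify it with $\sum_a\xi(a)e^a$. Then \eqref{eq:linP} and \eqref{eq:linS} are immediate and $\xi_\infty=0$, so $\xi\in\mathfrak{grtm}(N)$.

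Let $\mathcal B_N$ be the space of $\Q$-valued functions on $\{(a,b,c)\in\mu_N^3\mid abc=1\}$ that are alternating under permutations and invariant under $(a,b,c)\mapsto(1/a,1/b,1/c)$. For $\beta\in\mathcal B_N$ and an odd function $\alpha$, put
\begin{gather*}
B(a,b)=\beta(a,b/a,1/b)+\tfrac12\bigl(\alpha(b)-\alpha(a)+\alpha(b/a)\bigr),\\
\psi_{\alpha,\beta}=\sum_a\alpha(a)[e^0,e^a]+\tfrac12\sum_{a,b}B(a,b)[e^a,e^b].
\end{gather*}
Note that $B(b,a)=-B(a,b)$.

\begin{lem}\label{lem:wt2}
We have $\psi_{\alpha,\beta}\in\mathfrak{grtm}(N)$. For $d\mid N$, the element $\delta_d\psi_{\alpha,\beta}$ is given by the same formula at level $N/d$, with $\alpha$ and $\beta$ restricted. So is $\pi_d\psi_{\alpha,\beta}$, with $\alpha$ and $\beta$ replaced by $d\alpha$ and $\beta$ summed over the fibers of the $d$-th power map.
\end{lem}

\begin{proof}
The statements on $\delta_d$ and $\pi_d$ follow by substitution. Put $\psi=\psi_{\alpha,\beta}$. Then $\delta_N\psi=0$. We have $[t^{23}_a,t^{24}_{ab}]=[t^{24}_{ab},t^{34}_b]$, so the left side of \eqref{eq:linP} minus the right side is
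\[
\sum_{a,b}\bigl(B(a,ab)+B(b,ab)-\alpha(ab)\bigr)[t^{23}_a,t^{24}_{ab}].
\]
Every coefficient vanishes by the definition of $B$.

Next, $\psi_\infty=\frac12\sum_{a,b}\alpha(b/a)[e^a,e^b]$, which is invariant under $\tau_\zeta$. In \eqref{eq:linS}, the terms containing $e^0$ cancel, because $[e^0,\psi_\infty]=\sum_{a,b}\alpha(b/a)[e^a,[e^0,e^b]]$. The remaining terms are
\[
\tfrac12\sum_{a,b,c}\Bigl(\beta(a/c,b/a,c/b)-\tfrac12\bigl(\alpha(a/c)+\alpha(b/a)+\alpha(c/b)\bigr)\Bigr)[e^c,[e^a,e^b]].
\]
The coefficient is cyclically invariant in $(a,b,c)$, so the sum vanishes by the Jacobi identity.
\end{proof}

Let $p(n)$ be the number of partitions of $n$ into three distinct positive parts. It is the integer nearest to $(n-3)^2/12$.

\begin{lem}\label{lem:count}
We have $\dim\mathcal B_N=p(N)$. If $N\geq8$, $N\neq9$, and $N$ is divisible by $2$ or $3$, then
\begin{equation}\label{eq:ineq}
p(N)-\sum_{\ell\mid N,\ \ell\text{ prime}}p(N/\ell)>\binom u2,\qquad u=\frac{\varphi(N)}2+\omega(N)-1.
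\end{equation}
\end{lem}

\begin{proof}
An element of $\mathcal B_N$ vanishes on triples with two equal entries or with an entry $1$. Any other triple is $(\zeta^i,\zeta^j,\zeta^k)$ with distinct $0<i,j,k<N$ of sum $N$ or $2N$. Inversion exchanges these two sums. This gives the dimension.

Let $q=2$ if $N$ is even, and $q=3$ otherwise. Suppose first that $N\geq20$. We have $(n-3)^2-4\leq12p(n)\leq(n-3)^2+3$, and in particular $12p(n)\leq n^2$ for $n\geq2$. So twelve times the left side of \eqref{eq:ineq} is at least
\[
\Bigl(1-\sum_{\ell\mid N}\ell^{-2}\Bigr)N^2-(6-6/q)N-7.
\]
The sum of $\ell^{-2}$ over all primes is less than $0.453$. Hence this bound is at least $0.547N^2-3N-7$ if $q=2$, and at least $0.797N^2-4N-7$ if $q=3$.

The residues modulo $N$ that are not divisible by $q$ include the units and the classes $\pm\ell$ for the primes $\ell\neq q$ dividing $N$. These are all distinct, except that $\ell\equiv-\ell$ when $N=2\ell$. Thus $u\leq N/4+1/2$ if $q=2$, and $u\leq N/3$ if $q=3$. So $12\binom u2$ is at most $\frac38N^2$ and $\frac23N^2-2N$, respectively. This proves \eqref{eq:ineq} for $N\geq20$. The remaining cases are as follows.
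\[
\begin{array}{c|ccccccc}
N&8&10&12&14&15&16&18\\ \hline
\text{left side}&2&4&6&9&12&12&15\\
\text{right side}&1&3&3&6&10&6&6
\end{array}\qedhere
\]
\end{proof}

The elements $[e^a,[e^0,e^b]]$, $a,b\in\mu_N$, form a basis of the part of $\ff_N$ of weight three and depth two. For $\psi$ of weight three, let $F_{i,j}(\psi)$ be its coefficient for $(a,b)=(\zeta^i,\zeta^j)$. Write $\xi_i=\xi(\zeta^i)$ and $\alpha_i=\alpha(\zeta^i)$.

\begin{lem}\label{lem:wt3}
Let $\xi$ be even, and let $\chi$ be an element of weight two whose part of depth one is $\sum_a\alpha(a)[e^0,e^a]$. Then
\[
F_{i,j}(\{\xi,\chi\})=\xi_i(\alpha_j-\alpha_{j-i})+\xi_{j-i}(\alpha_i-\alpha_j).
\]
\end{lem}

\begin{proof}
The terms $[\xi,\chi]$ and $-D_\chi\xi$ contribute $\xi_i\alpha_j$ and $-\xi_i\alpha_{j-i}$. The part of depth two of $D_\xi\chi$ is $\sum_{a,b}\alpha(a)\xi(b/a)[e^0,[e^a,e^b]]$. It gives the last term, since $[e^0,[e^a,e^b]]=[e^a,[e^0,e^b]]-[e^b,[e^0,e^a]]$.
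\end{proof}

\section{The proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:strong}]
By Proposition \ref{prop:motivic}, we have morphisms $\mathcal U_N\to\FOLD(N)\to Z_N$. They give homomorphisms of connected graded $\Q$-algebras
\[
\mathcal O(Z_N)\to\mathcal O(\FOLD(N))\to\mathcal O(\mathcal U_N).
\]
By Proposition \ref{prop:inj}, the morphism $\FOLD(N)\to Z_N$ is injective on tangent spaces at $1$, in each weight. So the first homomorphism is surjective on indecomposable elements, and hence surjective by induction on the weight. The composite is bijective by Theorem \ref{thm:basis}. Therefore both homomorphisms are isomorphisms, which proves Theorem \ref{thm:strong}.

The subscheme in Theorem \ref{thm:main} contains $\im(\lambda_N)$ by Proposition \ref{prop:motivic}, and it is contained in $\FOLD(N)$. Theorem \ref{thm:main} follows.
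\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
It suffices to find an element of $\mathfrak{grtmd}(N)$ outside $\mm$.

Suppose first that $N\notin\{4,6,9\}$, and consider the elements $\psi_{0,\beta}$. By Lemma \ref{lem:wt2}, the relation \eqref{eq:linD} says that $\beta$ on triples in $\mu_{N/d}$ equals the sum of $\beta$ over their $d$-th roots with product $1$. For a prime $d=\ell$, this imposes at most $p(N/\ell)$ linear conditions. The relations for composite $d$ follow from these by iteration. So the elements $\psi_{0,\beta}$ lying in $\mathfrak{grtmd}(N)$ form a space whose dimension is at least the left side of \eqref{eq:ineq}. They have no part of depth one. By Theorem \ref{thm:DG}, those that lie in $\mm$ lie in $[\mm_1,\mm_1]$, which has dimension at most $\binom u2$. Lemma \ref{lem:count} finishes this case.

Now let $N\in\{4,6,9\}$. We define a linear form $L$ in weight three as follows. The last column gives its value on $\{\xi,\chi\}$ for even $\xi$ and odd $\alpha$, computed with Lemma \ref{lem:wt3}.
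\[
\begin{array}{c|l|l}
N&L&L(\{\xi,\chi\})\\ \hline
4&F_{2,1}-3F_{1,1}&2(\xi_2-2\xi_1)\alpha_1\\[2pt]
6&F_{1,1}&\xi_1\alpha_1\\[2pt]
9&G_1+G_4+G_7-3F_{3,3}&3(\xi_1+\xi_4+\xi_7-\xi_3)\alpha_3
\end{array}
\]
Here $G_i=F_{3i,2i}+2F_{3i,i}+F_{2i,i}+F_{i,i}$. Its value on $\{\xi,\chi\}$ is
\[
3\xi_{3i}(\alpha_i+\alpha_{2i})+(\xi_i+2\xi_{2i})\alpha_{3i},
\]
and the last row follows because $2\cdot\{1,4,7\}=-\{1,4,7\}$ modulo $9$.

For $\xi\in\mm_1$, Theorem \ref{thm:DG} gives $\xi_2=2\xi_1$ when $N=4$, $\xi_1=0$ when $N=6$, and $\xi_3=\xi_1+\xi_4+\xi_7$ when $N=9$. So $L$ vanishes on $[\mm_1,\mm_2]$. By Theorem \ref{thm:DG} again, it vanishes on every element of $\mm_3$ with no part of depth one.

Take $\xi=e^\zeta+e^{1/\zeta}$, and let $\alpha$ be the odd function determined by
\[
\alpha_1=1\ \ (N=4),\qquad\alpha_1=\alpha_2=1\ \ (N=6),\qquad\alpha_1=\alpha_2=\alpha_4=0,\ \alpha_3=1\ \ (N=9).
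\]
Then $\psi=\{\xi,\psi_{\alpha,0}\}$ lies in $\mathfrak{grtm}(N)$. For every divisor $d>1$ of $N$ we have $\delta_d\xi=0$. Also $\alpha$ sums to zero on each fiber of the $d$-th power map, so $\pi_d\psi_{\alpha,0}=0$ by Lemma \ref{lem:wt2}. Hence $\delta_d\psi=\pi_d\psi=0$, and $\psi\in\mathfrak{grtmd}(N)$. The element $\psi$ has no part of depth one, and $L(\psi)$ equals $-4$, $1$ and $3$ in the three cases. Thus $\psi\notin\mm$.
\end{proof}

\end{document}
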